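# Truncated convolution and spherical varieties

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Let $G$ be a connected reductive group defined over $\mathbf F_q$, with Frobenius map $F$. We work over an algebraic closure $\mathbf k$ of $\mathbf F_q$. Call a $G$-variety *spherical* if a Borel subgroup has finitely many orbits on it. This paper treats two problems about spherical varieties $X,X'$:

(a) when $X$ is defined over $\mathbf F_q$, find the multiplicity of each irreducible representation of $G^F$ in the permutation module $\bar{\mathbf Q}_l[X^F]$;

(b) classify the character sheaves on $(X\times X')/G$, for example on $H\backslash G/H'$ where $H,H'$ are spherical subgroups.

For symmetric spaces, Lusztig [L1] computed the multiplicities of the Deligne–Lusztig virtual representations; see [S] for spherical varieties. This settles (a) for groups such as $GL_n$ [H], but in general it does not separate the members of a family. The case $G(\mathbf F_{q^2})/G(\mathbf F_q)$ is solved in [L2], and bounds for the multiplicities are given in [AA]. The sheaves in (b) were introduced for symmetric spaces by Ginzburg [Gi] and Grojnowski [Gr]. I know of no earlier general solution of either problem.

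Lusztig attaches to a two-sided cell $\mathbf c$ a semisimple monoidal category $\mathcal J_{\mathbf c}$ whose product is truncated convolution. He proves in [L4] that its centre is the category of character sheaves of $G$ belonging to $\mathbf c$; see [BFO2] for characteristic zero. Representations of $G^F$ and the non-unipotent case are treated in [L5], [L6], [L7], [LY].

We solve (a) and (b) in terms of these categories. The Borel-equivariant perverse sheaves on $X$ give a finite semisimple module category $\mathcal M_{\mathbf c}$ over $\mathcal J_{\mathbf c}$. Its indecomposable summands are cells of the Hecke module of $X$ studied in [MS]; for a symmetric space they are the Harish-Chandra cells. We prove:

(c) *the character sheaves on $(X\times X')/G$ belonging to $\mathbf c$ are the simple objects of $\mathcal M'_{\mathbf c}\boxtimes_{\mathcal J_{\mathbf c}}\mathcal M_{\mathbf c}$* (Theorem 3.6);

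(d) *the multiplicity of every irreducible representation of $G^F$ in $\bar{\mathbf Q}_l[X^F]$ is given by the trace of $F$ on $\mathcal M_{\mathbf c}$* (Theorem 4.2).

There is no restriction on $q$, on the centre of $G$, or on the representation. Theorem 3.6 applies to any spherical $G\times G$-variety. The classification theorems of [L4]–[L7] correspond to the variety $G$, with or without a Frobenius twist.

In the unipotent case (d) is very concrete. Let $G$ be split and let $\mathbf c$ be non-exceptional, with associated finite group $\Gamma$. The representations belonging to $\mathbf c$ are indexed by pairs $(g,\sigma)$ with $g\in\Gamma$, $\sigma\in\operatorname{Irr}Z_\Gamma(g)$. The variety $X$ determines a finite $\Gamma$-set $Y$ with an action of $F$, and

(e) *the multiplicity of $(g,\sigma)$ in $\bar{\mathbf Q}_l[X^F]$ is that of $\sigma$ in a monomial representation of $Z_\Gamma(g)$ whose lines are indexed by $\{y\in Y;\ gFy=y\}$* (Theorem 5.2).

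For classical groups it follows that each $F$-stable cell of $X$ contributes, without multiplicity, one affine Lagrangian subspace of a family (Corollary 5.3).

The weight argument in §3 follows the plan of [L4, §6]. The Lefschetz operators, used for $\mathcal J_{\mathbf c}$ by Elias and Williamson [EW], replace the long comparison of central structures in [L4, §7]. The passage from modules over the Hecke category to modules over $\mathcal J_{\mathbf c}$ is modelled on [MMMTZ]. Untruncated analogues of (c) in characteristic zero appear in [BN], [BGO]. The class map of §4 comes from the formalism of categorical traces; see [GKRV] and, for $G^F$, [GRV], [R].

**0.2.** *Notation.* Fix an $F$-stable Borel subgroup $B_0$, with torus quotient $T$, and an integer $n\ge1$ prime to $q$. Put
$$B=\{(b,t)\in B_0\times T;\ b\text{ has image }t^n\},\qquad \beta=\dim B .$$
This is a connected finite covering of $B_0$, and it acts on $G$-varieties through $B_0$. A $B$-equivariant sheaf is a sum of sheaves which are $B_0$-equivariant up to a Kummer local system of order dividing $n$. The unipotent case is $n=1$.

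For a quotient stack $\mathcal Y$ let $\mathcal D(\mathcal Y)$ be the bounded constructible derived category of $\bar{\mathbf Q}_l$-sheaves. The symbols $H^j,\tau_{\le j},\mathcal D^{\ge j}$ refer to the perverse $t$-structure, whose heart is $\mathcal P(\mathcal Y)$. "Simple" means simple perverse. A *constituent* of $K$ is a composition factor of some $H^jK$. We write $\mathbb D$ for Verdier duality, $\omega$ for the dualizing complex and $\langle j\rangle$ for $[j](j/2)$. The equivalence $F_*$ is denoted by $F$.

Morphisms are taken over $\mathbf k$. To speak of weights, we choose a finite field over which everything under discussion is defined, and give the simple objects pure structures of weight $0$. The Frobenius of that field then acts on the spaces of morphisms.

## Contents

1. Preliminaries.
2. Truncated convolution on a spherical variety.
3. Truncated induction and character sheaves.
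4. Multiplicities in permutation modules.
5. The unipotent case.

## 1. Preliminaries

**1.1.** Let $\mathcal H=\mathcal D(B\backslash G/B)$. For a $G$-variety $X$ put $\mathcal X=B\backslash X$ and consider
$$(B\backslash G/B)\times\mathcal X\xleftarrow{\ p\ }B\backslash G\times^BX\xrightarrow{\ m\ }\mathcal X .$$
Set $L*M=m_!\,p^*(L\boxtimes M)\langle\beta\rangle$. The same definition applies to right actions, and when $X$ is further divided by a commuting action.

The map $p$ is smooth of relative dimension $\beta$. The map $m$ is a finite gerbe followed by a projective morphism with fibre $G/B_0$. Hence convolution commutes with $\mathbb D$, and convolution with a pure complex of weight $0$ preserves upper and lower bounds on weights.

The category $\mathcal H$ is monoidal; let $\delta$ be its unit. A simple $L\in\mathcal H$ has a left and right dual $L^\vee$, the Verdier dual of its pullback under inversion. We write $\mathrm{ev}:L^\vee*L\to\delta$ and $\mathrm{coev}:\delta\to L*L^\vee$.

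Fix a character of $B_0$ defining an ample line bundle on $G/B_0$, and let $\eta$ be its Chern class. The middle copy of $B$ in $G\times^BX$ gives a morphism $\eta:L*M\to L*M[2]$, natural in $L$ and $M$, which we call the *middle class*. The decomposition theorem and the relative hard Lefschetz theorem [BBD] give:

(a) *If $L,M$ are simple, then $L*M$ is a direct sum of shifted simple objects, and $\eta^j:H^{-j}(L*M)\to H^j(L*M)$ is an isomorphism for $j\ge0$.*

**1.2.** The simple objects $L_w$ of $\mathcal H$ are indexed by a finite set, which is the Weyl group if $n=1$. This set is divided into two-sided cells, contains distinguished involutions, and carries Lusztig's function $\mathbf a$. That function is constant on two-sided cells and is preserved by $\vee$, $\mathbb D$ and $F$. We use the following facts.

(a) *If $L_z[j]$ is a summand of $L_x*L_y$, then $\mathbf a(z)\ge\max(\mathbf a(x),\mathbf a(y),|j|)$. If $|j|=\mathbf a(z)$, then $x,y,z$ lie in one two-sided cell.*

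(b) *The spaces $\operatorname{Hom}(L_z,\delta[j])$ and $\operatorname{Hom}(\delta,L_z[j])$ vanish for $j<\mathbf a(z)$. For $j=\mathbf a(z)$ they are lines if $z$ is distinguished, and are zero otherwise.*

(c) *Let $E$ be the sum of the $L_d$ with $d$ distinguished and $\mathbf a(d)=a$. The sum of the summands $L_z$ of $H^{-a}(E*E)$ with $\mathbf a(z)=a$ is isomorphic to $E$.*

For $n=1$ see [L3, §§14, 15, 18] and [L4, 1.3, 8.4]. For general $n$ see [L6]; they also follow from the case $n=1$ by the endoscopic equivalences of [LY].

**1.3.** Let $\Sigma$ be a set of isomorphism classes of simple objects on $\mathcal Y$. Let $\mathcal D_\Sigma$ consist of the complexes all of whose constituents lie in $\Sigma$, and let $\bar{\mathcal D}=\mathcal D/\mathcal D_\Sigma$ be the Verdier quotient.

Truncation preserves the class of morphisms being inverted. Hence the $t$-structure descends to $\bar{\mathcal D}$, with heart the Serre quotient $\bar{\mathcal P}$ of $\mathcal P$. The semisimple perverse sheaves having no summand in $\Sigma$ form a full subcategory of $\bar{\mathcal P}$. A pair of adjoint functors which preserve subcategories of this kind induces a pair of adjoint functors on the quotients. Our sets $\Sigma$ will be finite, so Frobenius acts on morphisms in $\bar{\mathcal D}$ between mixed complexes.

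**Lemma 1.4.** *Let $P\in\mathcal D^{\le0}(\mathcal Y)$ have weights $\le0$, and let $P_0$ be the largest quotient of $H^0P$ of weight $0$. Let $K\in\mathcal D^{\ge0}(\mathcal Y')$ have weights $\ge0$, and let $K_0$ be the largest subobject of $H^0K$ of weight $0$. Let $C:\mathcal D(\mathcal Y')\to\mathcal D(\mathcal Y)$ be convolution with a pure complex of weight $0$, and assume that $C$ sends perverse sheaves into $\bar{\mathcal D}^{\ge-m}$.*

*Then $\operatorname{Hom}_{\bar{\mathcal D}}(P,C(K)[j])=0$ for $j<-m$. Moreover*
$$\operatorname{Hom}_{\bar{\mathcal D}}(P_0,C(K_0)[-m])\to\operatorname{Hom}_{\bar{\mathcal D}}(P,C(K)[-m])$$
*is injective, and its image is the part of weight $-m$.*

We have $C(K)\in\bar{\mathcal D}^{\ge-m}$, which gives the vanishing. The target of the map is
$$\operatorname{Hom}_{\bar{\mathcal P}}\bigl(H^0P,\ H^{-m}C(H^0K)\bigr).$$
This expression is left exact in each of $H^0P$ and $H^0K$. If these two arguments are replaced by pure perverse sheaves of weights $i$ and $j$, it is pure of weight $j-i-m$, since pure perverse sheaves are semisimple over $\mathbf k$. Now use the weight filtrations of $H^0P$ and $H^0K$, for which $i\le0\le j$. The lemma follows.

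We shall also use the following remark, and its dual for $P$. The sheaf $K_0$ is semisimple over $\mathbf k$. So if the socle of $H^0K$ over $\mathbf k$ is pure of weight $0$, it equals $K_0$.

## 2. Truncated convolution on a spherical variety

**2.1.** In this section $\mathcal X$ is either $B\backslash X$ with $X$ a spherical $G$-variety, or $B\backslash Z/B$ with $Z$ a spherical $G\times G$-variety. It carries finitely many simple objects, and $\mathcal H$ acts on the left on $\mathcal D(\mathcal X)$.

The *level* $\mathbf a(M)$ of a simple $M$ is the largest $\mathbf a(w)$ such that $M$ is a constituent of $L_w*M_0$ for some simple $M_0$. By 1.2(a), each constituent of $L_w*M$ has level at least $\max(\mathbf a(w),\mathbf a(M))$. For $\mathcal X=B\backslash G/B$ the level of $L_w$ is $\mathbf a(w)$.

We fix an integer $a\ge0$ until the end of §4. In this section $\bar{\mathcal D}$ is the quotient by the simple objects of level $>a$. Convolution descends to it, and $L_w$ acts on it as zero if $\mathbf a(w)>a$.

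**Lemma 2.2.** *Let $M$ be simple. In $\bar{\mathcal D}$ the complex $L_w*M$ is concentrated in degrees $[-a,a]$. If a simple $M'$ of level $\le a$ occurs in $H^{-a}(L_w*M)$, then $\mathbf a(w)=\mathbf a(M)=\mathbf a(M')=a$, and $M$ occurs in $H^{-a}(L_w^\vee*M')$.*

Let $m$ be the largest integer such that $H^{-m}(L_w*M)\ne0$ in $\bar{\mathcal P}$ for some $w,M$. By 1.1(a), all $L_w*M$ lie in degrees $[-m,m]$. Suppose that $M'$ is nonzero in $\bar{\mathcal P}$ and occurs in $H^{-m}(L_w*M)$. Then
$$0\ne\operatorname{Hom}_{\bar{\mathcal D}}(M',L_w*M[-m])=\operatorname{Hom}_{\bar{\mathcal D}}(L_w^\vee*M',M[-m]).$$
Hence $M$ is nonzero in $\bar{\mathcal P}$ and occurs in $H^m(L_w^\vee*M')\cong H^{-m}(L_w^\vee*M')$. It follows that $M[2m]$ is a summand of $L_w^\vee*L_w*M$.

In $\bar{\mathcal D}$ the last complex is a sum of objects $L_z*M[j]$ with $j\le\mathbf a(z)\le a$. Thus $2m\le a+m$, that is, $m\le a$.

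If $m=a$, some summand $L_z[j]$ of $L_w^\vee*L_w$ has $j=\mathbf a(z)=a$. Then $\mathbf a(w)=a$ by 1.2(a). So $M$ and $M'$ have level $\ge a$, and therefore level $a$. The lemma is proved.

**2.3.** Let $\mathcal M$ be the full subcategory of $\bar{\mathcal D}(\mathcal X)$ whose objects are the direct sums of objects $M[-a]$, with $M$ simple of level $a$. When $\mathcal X=B\backslash G/B$ we call it $\mathcal J$.

For $L\in\mathcal J$, $M\in\mathcal M$, Lemma 2.2 shows that $L*M\in\bar{\mathcal D}^{\ge a}$ and that
$$L\bullet M:=\tau_{\le a}(L*M)$$
lies in $\mathcal M$. It also shows that, for any bracketing,

(a) $\operatorname{Hom}(M',L_1\bullet\dots\bullet L_r\bullet M)=\operatorname{Hom}_{\bar{\mathcal D}}(M',L_1*\dots*L_r*M)$ for $M'\in\mathcal M$.

So $\bullet$ inherits a coherent associativity constraint from $*$. We truncate in the lowest degree and [L4] in the highest; Verdier duality exchanges the two conventions.

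Put $\mathbf 1=E[-a]$, with $E$ as in 1.2(c). Choose $\epsilon:\mathbf 1\to\delta$ nonzero on each summand. Let $L$ be simple in $\mathcal J$. Decompose $L^\vee*L$ into shifted simple objects. By 1.2(a),(b), the map $\mathrm{ev}$ can be nonzero only on summands $L_d[-a]$ with $d$ distinguished and $\mathbf a(d)=a$. Hence

(b) *$\mathrm{ev}=\epsilon\circ p_L$, where $p_L:L^\vee*L\to\mathbf 1$ is nonzero on $H^a$.*

We show:

(c) *If $M$ is simple of level $a$, then $\epsilon*M:\mathbf 1*M\to M$ is a split epimorphism in $\mathcal D(\mathcal X)$. The induced map $\mathbf 1\bullet M'\to M'$ is an isomorphism for every $M'\in\mathcal M$.*

The identity of $L$ factors as $L\to L*L^\vee*L\to L$, where the second map evaluates the first two factors. By (b), applied to the dual of $L$, it therefore factors through $\epsilon*L$. So $\epsilon*N$ is a split epimorphism for $N=L*M_0$, and hence for every shifted summand $N$ of such a complex. This proves the first assertion.

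For $M'\in\mathcal M$ we can now write $\mathbf 1\bullet M'\cong M'\oplus M''$, where $M''$ is the kernel of the induced map. Apply $\mathbf 1\bullet$ and use 1.2(c). We get $\mathbf 1\bullet M''=0$. Since $\mathbf 1\bullet M''$ maps onto $M''$, we have $M''=0$. This proves (c).

The same holds for right actions. All the unit maps are induced by $\epsilon$, so they satisfy the triangle axiom. Thus $\mathcal J$ is a monoidal category with unit $\mathbf 1$, and $\mathcal M$ is a module category over it.

By 1.2(a) we have $\mathcal J=\bigoplus\mathcal J_{\mathbf c}$, summed over the two-sided cells with $\mathbf a(\mathbf c)=a$. Correspondingly $\mathbf 1=\bigoplus\mathbf 1_{\mathbf c}$ and $\mathcal M=\bigoplus\mathcal M_{\mathbf c}$, where $\mathcal M_{\mathbf c}=\mathbf 1_{\mathbf c}\bullet\mathcal M$.

**2.4.** We shall need an explicit form of the rigidity of $\mathcal J$. The argument is that of [EW]. For $L$ simple in $\mathcal J$ put $L^*=L^\vee[-2a]\in\mathcal J$, and let $e_L:L^*\bullet L\to\mathbf 1$ be induced by $p_L\circ\eta^a$. Then:

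(a) *$L^*$ is a dual of $L$ in $\mathcal J$, with evaluation $e_L$.*

As in 2.3(b), $\mathrm{coev}$ factors through a map $i:\mathbf 1[2a]\to L*L^\vee$. This induces $c_L:\mathbf 1\to L\bullet L^*$. The morphism
$$g=(L*\mathrm{ev})\circ(i*L):\mathbf 1*L[2a]\to L$$
is a split epimorphism, so it is nonzero on $H^{3a}(\mathbf 1*L)$.

The composite $(L\bullet e_L)\circ(c_L\bullet L)$ is the map induced by $g\circ\eta^a$ on $H^a(\mathbf 1*L)$. It is nonzero by 1.1(a). After rescaling $c_L$ it is the identity of $L$. The other zigzag is then a nonzero idempotent endomorphism of the simple object $L^*$, so it is also the identity. This proves (a).

**2.5.** From 2.3(c) and 1.1(a) we obtain:

(a) *If $M$ is simple of level $a$, its identity factors in $\mathcal D(\mathcal X)$ as $M\to\mathbf 1*M\xrightarrow{\eta^a}\mathbf 1*M[2a]\to M$.*

Define a *cell of $X$* to be the set of simple objects in an indecomposable summand of some module category $\mathcal M_{\mathbf c}$. These are the usual cells of the Hecke module, by the following statement.

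(b) *If $M,M'$ are simple of level $a$ and $M'$ is a constituent of $L_w*M$, then $M'[-a]$ is a summand of $L\bullet M[-a]$ for some $L\in\mathcal J$.*

By (a), the identity of $L_w*M$ factors through the middle class $\eta^a$ on $(L_w*\mathbf 1)*M$. Decompose $L_w*\mathbf 1$. We find $z$ such that $\eta^a$ is nonzero on the $M'$-isotypic part of $\bigoplus_jH^j(L_z*M)$. So $M'$ occurs there in two degrees differing by $2a$. By Lemma 2.2 these degrees are $\pm a$ and $\mathbf a(z)=a$. This proves (b).

## 3. Truncated induction and character sheaves

**3.1.** Let $Z$ be a spherical $G\times G$-variety, with action written $g_1zg_2^{-1}$. Put $\mathcal Z=B\backslash Z/B$. Let $Z/B$ and $Z/G$ be the quotients by conjugation. Consider
$$\mathcal Z\xleftarrow{\ f\ }Z/B\xrightarrow{\ \pi\ }Z/G,\qquad\chi=\pi_!f^*\langle\beta\rangle .$$
A *character sheaf* on $Z/G$ is a constituent of $\chi(N)$ for some simple $N$.

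The functor $\chi$ commutes with $\mathbb D$ and preserves purity. Its right adjoint $\zeta=f_*\pi^!\langle-\beta\rangle$ preserves lower bounds on weights. Its left adjoint is $\mathbb D\zeta\mathbb D$.

The class $\eta$ on $Z/B$ gives a natural map $\chi\to\chi[2]$, the *outer class*. The analogue of 1.1(a) holds for $\chi(N)$ and this class.

The complexes $\chi(L*N)$ and $\chi(N*L)$ are direct images of one and the same complex on $(Z\times(G/B)^2)/G$. They differ only in which of the two copies of $G/B$ is integrated first. This gives a natural isomorphism
$$\gamma:\chi(L*N)\to\chi(N*L),$$
which exchanges the middle and outer classes. Using three copies of $G/B$ one sees that $\gamma$ is compatible with products in $L$.

**3.2.** We describe $\zeta\chi$. The constructions of 3.1 apply to the stack $Z_0=(G/B)\times(B\backslash G)$. Here
$$B\backslash Z_0/B=(B\backslash G/B)^2,\qquad Z_0/G=B\backslash G/B,\qquad\chi(L\boxtimes L')=L'*L .$$

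Let $N'\in\mathcal D(\mathcal Z)$. For a complex $K$ on $Z_0$, let $K\star N'$ be its convolution with $N'$ along the action map $G\times^BZ\times^BG\to Z$. This operation is $G\times G$-equivariant, so it is defined on both quotients of $Z_0$. On the first we have $(L\boxtimes L')\star N'=L*N'*L'$. On the second we have $L\star N'=\chi(N'*L)$.

By base change and the Künneth formula, $\star N'$ commutes with $\chi$ and $\zeta$, compatibly with their adjunction. Put $\mathbf A=\zeta(\delta)\in\mathcal D((B\backslash G/B)^2)$. We obtain:

(a) $\zeta\chi(N')=\mathbf A\star N'$.

(b) *$\operatorname{Hom}(L\boxtimes L',\mathbf A[j])=\operatorname{Hom}(L'*L,\delta[j])$. The map $L*N'*L'\to\zeta\chi(N')[j]$ defined by an element $\phi$ of this space is adjoint to $\chi(N'*\phi)\circ\gamma$.*

For simple $L,L'$ the space in (b) is $\operatorname{Hom}(L',L^\vee[j])$. Hence $\mathbf A\in\mathcal D^{\ge0}$, and the maps $\mathrm{ev}$ identify the socle of $H^0\mathbf A$ with $\bigoplus_wL_w\boxtimes L_w^\vee$. Since $\mathbf A$ has weights $\ge0$, the remark after Lemma 1.4 gives

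(c) $\mathbf A_0=\bigoplus_wL_w\boxtimes L_w^\vee$.

**3.3.** A simple $N$ on $\mathcal Z$ has a left level and a right level. The two actions commute, so neither lowers either level. The *level of a character sheaf* $A$ is the largest left or right level of a simple $N$ such that $A$ is a constituent of $\chi(N)$.

From now on $\bar{\mathcal D}(\mathcal Z)$ is the quotient by the simple objects having one of their levels $>a$, and $\bar{\mathcal D}(Z/G)$ is the quotient by the character sheaves of level $>a$.

The functors $\chi$ and $\mathbb D$ descend to these quotients. So does $\zeta$. Indeed, a character sheaf of level $>a$ is a shifted summand of some $\chi(N')$ with $N'$ zero in $\bar{\mathcal D}(\mathcal Z)$, and 3.2(a) applies. The left adjoint of $\chi$ therefore descends as well.

**Proposition 3.4.** *Let $N,N'$ be simple objects on $\mathcal Z$.*

(a) *In $\bar{\mathcal D}(Z/G)$ the complex $\chi(N)$ is concentrated in degrees $[-a,a]$.*

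(b) *The assignment $u\mapsto\Psi(u)=\chi(N'*\mathrm{ev})\circ\gamma\circ\chi(u)$ is a bijection*
$$\bigoplus_w\operatorname{Hom}_{\bar{\mathcal D}}(N,L_w*N'*L_w^\vee[-2a])\to\operatorname{Hom}_{\bar{\mathcal P}}(H^a\chi N,H^{-a}\chi N').$$

(c) *If $H^{-a}\chi N\ne0$ in $\bar{\mathcal P}$, both levels of $N$ are equal to $a$.*

By 3.2(a),
$$\operatorname{Hom}_{\bar{\mathcal D}}(\chi N,\chi N'[j])=\operatorname{Hom}_{\bar{\mathcal D}}(N,\mathbf A\star N'[j]).$$
Lemma 2.2, applied on both sides, shows that $\star N'$ sends perverse sheaves into $\bar{\mathcal D}^{\ge-2a}$. So we can use Lemma 1.4 with $P=N$, $K=\mathbf A$, $m=2a$. In particular the displayed space vanishes for $j<-2a$.

If $H^m\chi N\cong H^{-m}\chi N$ is nonzero in $\bar{\mathcal P}$, the space is nonzero for $N'=N$ and $j=-2m$. This proves (a).

By (a), for $j=-2a$ the space is the target of the map in (b). That target is pure of weight $-2a$. Hence the injection in Lemma 1.4 is a bijection. By 3.2(b),(c) it is $\Psi$. This proves (b).

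In (c), take $N'=N$ in (b). We find $w$ such that $H^{-2a}(L_w*N*L_w^\vee)\neq0$ in $\bar{\mathcal P}$. Then $H^{-a}(L_w*N)$ and $H^{-a}(N*L_w^\vee)$ are both nonzero, and Lemma 2.2 gives (c).

**3.5.** Let $\mathcal N\subset\bar{\mathcal D}(\mathcal Z)$ consist of the direct sums of objects $N[-a]$, with $N$ simple and both levels equal to $a$. By §2 it is a $\mathcal J$-bimodule category. Put $\mathcal N_{\mathbf c}=\mathbf 1_{\mathbf c}\bullet\mathcal N\bullet\mathbf 1_{\mathbf c}$.

Recall the trace of a bimodule category. A linear functor $\Phi$ on $\mathcal N$ is *cyclic* if it is given natural isomorphisms $\gamma:\Phi(L\bullet N)\to\Phi(N\bullet L)$ compatible with products and with the unit. The *tube category* has the same objects as $\mathcal N$, and its spaces of morphisms are
$$\bigoplus_L\operatorname{Hom}(N,L\bullet N'\bullet L^*),$$
where $L$ runs over the simple objects of $\mathcal J$. One composes by substituting and then decomposing $L\bullet L'$. A cyclic functor extends to the tube category by

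(a) $u\mapsto\Phi(N'\bullet e_L)\circ\gamma\circ\Phi(u)$.

The *trace* $\operatorname{Tr}(\mathcal N)$ is the idempotent completion of the tube category. A cyclic functor with idempotent complete target extends to it.

Let $\mathcal C_a(Z)$ be the category of direct sums of character sheaves of level $a$. For $N\in\mathcal N$ define the *truncated induction*
$$\underline\chi(N)=H^0(\chi N)\in\mathcal C_a(Z),$$
computed in $\bar{\mathcal P}$. By 3.4(a) we have $\underline\chi(L\bullet N)=H^0\chi(L*N)$, and likewise on the right. Hence the isomorphisms $\gamma$ of 3.1 make $\underline\chi$ a cyclic functor.

**Theorem 3.6.** *Truncated induction gives an equivalence $\operatorname{Tr}(\mathcal N)\to\mathcal C_a(Z)$. Consequently each character sheaf on $Z/G$ belongs to a unique two-sided cell $\mathbf c$, and those belonging to $\mathbf c$ are the simple objects of $\operatorname{Tr}(\mathcal N_{\mathbf c})$.*

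We first prove full faithfulness. Let $N,N'\in\mathcal N$. By 2.3(a) and Lemma 2.2, the morphisms $N\to N'$ in the tube category form the source of the bijection $\Psi$ in 3.4(b). Let $u:N\to L*N'*L^*$ be one of them.

The outer class commutes with $\chi(u)$. Under $\gamma$ it becomes the middle class between $L^*$ and $L$. Therefore
$$\Psi(u)\circ\eta^a=\chi\bigl(N'*(\mathrm{ev}\circ\eta^a)\bigr)\circ\gamma\circ\chi(u).$$
By 2.3(b) we have $\mathrm{ev}\circ\eta^a=\epsilon\circ p_L\circ\eta^a$. Here $p_L\circ\eta^a$ induces $e_L$, and $\epsilon$ induces the unit constraint. So on $H^0$ the right side is exactly the morphism 3.5(a) for $\Phi=\underline\chi$.

The map $\eta^a:H^0\chi N\to H^{2a}\chi N$ is an isomorphism and $\Psi$ is bijective. Hence $\underline\chi$ is fully faithful on the tube category, and therefore on $\operatorname{Tr}(\mathcal N)$.

Now let $A$ be a character sheaf of level $a$. It is a constituent of $\chi(N)$ for a simple $N$ with one level equal to $a$, say the left one; the other case is symmetric. By 2.5(a), the identity of $\chi(N)$ factors through the middle class $\eta^a$ on $\chi(\mathbf 1*N)$. Under $\gamma$ this is the outer class $\eta^a$ on $\chi(N*\mathbf 1)$.

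Decompose $N*\mathbf 1$ into shifted simple objects. For one of them, say $N_1$, the map $\eta^a$ is nonzero on the $A$-isotypic part of $\bigoplus_jH^j\chi N_1$. By 3.4(a), $A$ occurs in $H^{-a}\chi N_1$. By 3.4(c), $N_1[-a]\in\mathcal N$. Thus $A$ is a summand of $\underline\chi(N_1[-a])$, and the functor is an equivalence.

Finally, an object of $\mathbf 1_{\mathbf c}\bullet\mathcal N\bullet\mathbf 1_{\mathbf c'}$ with $\mathbf c\ne\mathbf c'$ is zero in the tube category, and there are no morphisms between different $\mathcal N_{\mathbf c}$. So $\operatorname{Tr}(\mathcal N)=\bigoplus_{\mathbf c}\operatorname{Tr}(\mathcal N_{\mathbf c})$. The theorem is proved.

**3.7.** For $Z=G$ we have $\mathcal N_{\mathbf c}=\mathcal J_{\mathbf c}$, whose trace is equivalent to its centre. This is the classification in [L4, 9.5] and [L6].

For $Z=X\times X'$, regard $X'$ as a right $G$-variety, with right module categories $\mathcal M'_{\mathbf c}$. Simple objects on $\mathcal Z$ are external products, so $\mathcal N_{\mathbf c}=\mathcal M_{\mathbf c}\boxtimes\mathcal M'_{\mathbf c}$. A cyclic functor on this category is the same as a $\mathcal J_{\mathbf c}$-balanced functor. Hence its trace is $\mathcal M'_{\mathbf c}\boxtimes_{\mathcal J_{\mathbf c}}\mathcal M_{\mathbf c}$, which is 0.1(c).

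## 4. Multiplicities in permutation modules

**4.1.** Let $Z_1$ be $G$ with the action $(g_1,g_2):z\mapsto g_1zF(g_2)^{-1}$. By Lang's theorem, perverse sheaves on $Z_1/G$ are representations of $G^F$. The category $\mathcal D(B\backslash Z_1/B)$ is $\mathcal H$, with right action twisted by $F$. The functor $\chi$ computes the cohomology of Deligne–Lusztig varieties with coefficients. By [DL, 7.7], every irreducible representation of $G^F$ is therefore a character sheaf on $Z_1/G$ once $n$ is sufficiently divisible.

Let $\mathcal J^F$ be $\mathcal J$ with right action twisted by $F$. By Theorem 3.6, every irreducible representation of level $a$ has the form
$$\rho=e\cdot\underline\chi(L),$$
where $L\in\mathcal J$ and $e$ is a primitive idempotent in the endomorphism algebra of $L$ in the tube category of $\mathcal J^F$.

Let $X$ be a spherical $G$-variety defined over $\mathbf F_q$, and let $\mathcal M$ be as in 2.3. Then $F$ acts on $\mathcal M$, with $F(L\bullet M)=FL\bullet FM$. Define the *trace of $F$ on $\mathcal M$* to be the functor
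$$\vartheta(L)=\bigoplus_M\operatorname{Hom}(M,L\bullet FM),$$
where $M$ runs over the simple objects of $\mathcal M$. Composition identifies $\vartheta(L_1\bullet L_2)$ with
$$\bigoplus_{M,M'}\operatorname{Hom}(M,L_1\bullet M')\otimes\operatorname{Hom}(M',L_2\bullet FM).$$
The rule
$$(L_1\bullet v)\circ u\ \mapsto\ (L_2\bullet Fu)\circ v$$
defines an isomorphism $\vartheta(L_1\bullet L_2)\to\vartheta(L_2\bullet FL_1)$. These isomorphisms make $\vartheta$ a cyclic functor on $\mathcal J^F$.

**Theorem 4.2.** *There is an isomorphism of cyclic functors on $\mathcal J^F$*
$$\vartheta(L)\ \cong\ \operatorname{Hom}_{G^F}\bigl(\bar{\mathbf Q}_l[X^F],\underline\chi(L)\bigr).$$
*Hence the multiplicity of $\rho=e\cdot\underline\chi(L)$ in $\bar{\mathbf Q}_l[X^F]$ is*
$$\dim\ e\cdot\bigoplus_M\operatorname{Hom}(M,L\bullet FM).$$

The isomorphism is constructed in 4.3–4.5. Its compatibility with the cyclic structures is proved in 4.6.

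**4.3.** Let $Z_2=X\times X$, with action $(x,x')\mapsto(g_1x,F(g_2)x')$. We identify $\mathcal D(B\backslash Z_2/B)$ with $\mathcal D(\mathcal X\times\mathcal X)$, where $\mathcal X=B\backslash X$. The left and right levels of $M\boxtimes M'$ are $\mathbf a(M)$ and $\mathbf a(M')$.

Consider the $G\times G$-equivariant maps
$$Z_1\xleftarrow{\ p_1\ }G\times X\xrightarrow{\ p_2\ }Z_2,\qquad p_1(z,x')=z,\quad p_2(z,x')=(zx',x').$$
They give a functor $\Lambda=p_{2*}p_1^!$ with left adjoint $\Lambda'=p_{1!}p_2^*$, both on the quotients by $B\times B$ and on the quotients by $G$. By base change, $\Lambda$ and $\Lambda'$ commute with convolution and with $\chi$.

Let $I$ be the extension by zero of the constant sheaf along the graph of Frobenius $X/G\to Z_2/G$. On $\mathcal X\times\mathcal X$ put
$$D=(\mathrm{id},\mathrm{id})_*\omega,\qquad P=(\mathrm{id},F)_!\bar{\mathbf Q}_l .$$
Base change gives
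$$\Lambda'I=\bar{\mathbf Q}_l[X^F],\qquad\Lambda L=L*D\langle\beta\rangle,\qquad\mathbb D\zeta\mathbb D(I)=P\langle\beta\rangle ,$$
where $L\in\mathcal H$ acts on the first factor of $\mathcal X\times\mathcal X$. Therefore

(a) $\operatorname{Hom}(\bar{\mathbf Q}_l[X^F],\chi L)=\operatorname{Hom}(I,\Lambda\chi L)=\operatorname{Hom}(P,L*D)$.

**4.4.** We pass to the quotient categories of 3.3. Since $\Lambda$ and $\Lambda'$ commute with convolution and with $\chi$, they preserve the subcategories by which we divide. Let $V$ be an irreducible representation which is a character sheaf on $Z_1/G$.

If $V$ has level $>a$, then $\Lambda V$ is zero in $\bar{\mathcal D}(Z_2/G)$.

If $V$ has level $\le a$, let $K$ be a complex which is zero in $\bar{\mathcal D}(Z_2/G)$. Then
$$\operatorname{Hom}(K,\Lambda V)=\operatorname{Hom}(\Lambda'K,V)=0,$$
because $V$ is not a constituent of $\Lambda'K$ and $\mathcal D(Z_1/G)$ is semisimple. So morphisms into $\Lambda V$ are unchanged by passing to the quotient.

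The adjunctions descend, and 4.3(a) now gives:

(a) *$\operatorname{Hom}_{\bar{\mathcal D}}(P,L*D)=\operatorname{Hom}_{G^F}(\bar{\mathbf Q}_l[X^F],V_L)$, where $V_L$ is the part of level $\le a$ of $H^0\chi L$.*

In particular, for $L\in\mathcal J$ we have $V_L=\underline\chi(L)$. For $L=L_w[-a]$ the space in (a) is pure of weight $-a$.

**4.5.** For simple $M,M'$ on $\mathcal X$ we have
$$\operatorname{Hom}(M\boxtimes\mathbb DM',D[j])=\operatorname{Hom}(M,M'[j]),$$
$$\operatorname{Hom}(P,M\boxtimes\mathbb DFM'[j])=\operatorname{Hom}(M',M[j]).$$
Hence $D\in\mathcal D^{\ge0}$ and $P\in\mathcal D^{\le0}$. Their weights are $\ge0$ and $\le0$ respectively. In the notation of Lemma 1.4,
$$D_0=\bigoplus_MM\boxtimes\mathbb DM,\qquad P_0=\bigoplus_MM\boxtimes\mathbb DFM .$$

Let $L=L_w[-a]\in\mathcal J$. Apply Lemma 1.4 with $K=D$, $C=L_w*$ and $m=a$. By Lemma 2.2 the source of the injection there is $\vartheta(L)$. By 4.4(a) its target is pure of weight $-a$. So it is an isomorphism
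$$\vartheta(L)\to\operatorname{Hom}_{\bar{\mathcal D}}(P,L*D)=\operatorname{Hom}_{G^F}(\bar{\mathbf Q}_l[X^F],\underline\chi L).$$

It can be written explicitly, up to a sign depending only on $a$ which comes from the shift in the definition of $\mathcal M$. For any complexes $L,M$ and any $u:M\to L*FM$, let $\operatorname{cl}(u)$ be the composite
$$P\to M\boxtimes\mathbb DFM\xrightarrow{\ u\boxtimes1\ }(L*FM)\boxtimes\mathbb DFM\to L*D ,$$
whose outer maps are the canonical ones. This also makes sense in the quotient categories. We take $u\mapsto\operatorname{cl}(u)$ as our isomorphism. It is natural in $L$.

**4.6.** It remains to compare the cyclic structures. We show:

(a) *For morphisms $u:M\to L_1*M'$ and $v:M'\to L_2*FM$ in $\mathcal D(\mathcal X)$, the isomorphism $\gamma$ carries $\operatorname{cl}((L_1*v)\circ u)$ to $\operatorname{cl}((L_2*Fu)\circ v)$.*

Regard complexes on $\mathcal X\times\mathcal X$ as kernels of functors, composed by $!$-pullback and $*$-pushforward. Then $D$ is the identity kernel and $L*D$ is the kernel of $L*$. We denote the latter by $L$, and the kernel of $F$ by $F$.

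For a kernel $K$ let $\operatorname{tr}(K)$ be the cohomology of its $!$-restriction to the diagonal. Transposition of the two factors gives $\operatorname{tr}(K_1K_2)=\operatorname{tr}(K_2K_1)$.

The space 4.3(a) is $H^0\operatorname{tr}(LF)$. Under this identification $\gamma$ is the cyclic symmetry
$$\operatorname{tr}(L_1L_2F)=\operatorname{tr}(L_2FL_1).$$
Indeed, both sides are the cohomology of the stack of triples $(x,b_0,b_1)\in X^F\times(G/B)^2$ modulo $G^F$, with $L_1$ placed at $(b_0,b_1)$ and $L_2$ at $(b_1,Fb_0)$. Both $\gamma$ and the cyclic symmetry are induced by $(x,b_0,b_1)\mapsto(x,b_1,Fb_0)$.

The kernel $E_M=M\boxtimes\mathbb DM$ represents the functor $N\mapsto R\operatorname{Hom}(M,N)\otimes M$, and the canonical map $E_M\to D$ is evaluation. We have $\operatorname{tr}(LFE_M)=R\operatorname{Hom}(M,L*FM)$, and $\operatorname{cl}$ is induced by $E_M\to D$. Likewise
$$\operatorname{tr}(L_1E_{M'}L_2FE_M)=R\operatorname{Hom}(M,L_1*M')\otimes R\operatorname{Hom}(M',L_2*FM).$$
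Apply the two maps $E_M\to D$ and $E_{M'}\to D$ to $u\otimes v$. Applying the one for $M'$ first gives $\operatorname{cl}((L_1*v)\circ u)$. Applying the one for $M$ first gives, after the cyclic symmetry, $\operatorname{cl}((L_2*Fu)\circ v)$. No sign occurs, since $u,v$ have degree $0$. This proves (a).

Now let $L_1,L_2\in\mathcal J$ and $M,M'\in\mathcal M$. By the decomposition theorem, morphisms $M\to L_1\bullet M'$ and $M'\to L_2\bullet FM$ lift to morphisms $u,v$ as in (a). Their composites span $\vartheta(L_1\bullet L_2)$. Passing to the quotient in (a), and using 2.3(a) and 4.4(a), we see that $\operatorname{cl}$ respects the cyclic structures.

An isomorphism of cyclic functors commutes with the tube morphisms 3.5(a), in particular with $e$. Theorem 4.2 is proved.

## 5. The unipotent case

**5.1.** In this section $n=1$ and $G$ is split. Frobenius acts by scalars, determined by the shifts, on the multiplicity spaces in $L_x*L_y$ (see [BY, §3.2]). So $F$ is isomorphic to the identity as a monoidal functor on $\mathcal J_{\mathbf c}$. We fix such an isomorphism. Then $F$ is a module autoequivalence of $\mathcal M_{\mathbf c}$.

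Assume that $\mathbf c$ involves none of the three exceptional cells in types $E_7,E_8$. Let $\Gamma$ be the finite group attached to $\mathbf c$ by Lusztig. By [BFO1], $\mathcal J_{\mathbf c}$ is the convolution category of $\Gamma$-equivariant sheaves on $\mathbf Y\times\mathbf Y$, for some finite $\Gamma$-set $\mathbf Y$.

Add a free orbit to $\mathbf Y$. We obtain an indecomposable multifusion category $\hat{\mathcal J}$ having both $\mathcal J_{\mathbf c}$ and $\mathrm{Vec}_\Gamma$ as corners $\varepsilon\hat{\mathcal J}\varepsilon$, where $\varepsilon$ is a summand of the unit. Module categories, bimodule categories and their functors extend uniquely from a corner to $\hat{\mathcal J}$; see [EGNO, §7.12].

Passing to a corner does not change the trace. The spaces of tube morphisms between objects of the corner are visibly the same. Moreover, choose $L\in\hat{\mathcal J}\varepsilon$ with $\mathbf 1\subset L\bullet L^*$. Any $N$ is a summand of $L\bullet L^*\bullet N$, which in the trace is isomorphic to the object $L^*\bullet N\bullet L$ of the corner. The functor $\vartheta$ restricts to the corresponding functor for the corner.

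We may thus replace $\mathcal J_{\mathbf c}$ by $\mathrm{Vec}_\Gamma$. The tube category of $\mathrm{Vec}_\Gamma$ is the linearized groupoid of the conjugation action of $\Gamma$ on itself. So the unipotent representations belonging to $\mathbf c$ are labelled $\rho_{g,\sigma}$, where $g\in\Gamma$ and $\sigma\in\operatorname{Irr}Z_\Gamma(g)$ are taken up to conjugacy.

The category $\mathcal M_{\mathbf c}$ corresponds to a module category over $\mathrm{Vec}_\Gamma$. Let $Y$ be its set of simple objects. This is a finite $\Gamma$-set with a commuting permutation $F$, and its orbits correspond to the cells of $X$ belonging to $\mathbf c$. For $y\in Y$, the lines $\operatorname{Hom}(y,hy)$, $h\in\Gamma_y$, span a twisted group algebra of the stabilizer $\Gamma_y$. Define $Y'$ in the same way for $X'$.

**Theorem 5.2.** (a) *The multiplicity of $\rho_{g,\sigma}$ in $\bar{\mathbf Q}_l[X^F]$ is the multiplicity of $\sigma$ in the monomial representation*
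$$\vartheta(g)=\bigoplus_{y\in Y;\ gFy=y}\operatorname{Hom}(y,gFy)$$
*of $Z_\Gamma(g)$.*

(b) *The character sheaves on $(X\times X')/G$ belonging to $\mathbf c$ are indexed by the $\Gamma$-orbits of triples $(y,y',\tau)$. Here $(y,y')\in Y\times Y'$, and $\tau$ is a simple module over the twisted group algebra*
$$\bigoplus_{h\in\Gamma_y\cap\Gamma_{y'}}\operatorname{Hom}(y,hy)\otimes\operatorname{Hom}(y',y'h^{-1}).$$

(c) *The multiplicity of $\rho_{g,\sigma}$ in $\bar{\mathbf Q}_l[X^{F^m}]$ is a periodic function of $m$.*

The endomorphism algebra of $g$ in the tube category is the group algebra of $Z_\Gamma(g)$, so (a) follows from Theorem 4.2.

The algebra in (b) is the endomorphism algebra of $y\boxtimes y'$ in the tube category. Two such objects are isomorphic if they lie in one $\Gamma$-orbit, and otherwise there are no morphisms between them. So (b) follows from Theorem 3.6.

The module endofunctors of $\mathcal M_{\mathbf c}$ form a multifusion category, which has finitely many invertible objects up to isomorphism. Hence some power of $F$ is isomorphic to the identity, and (c) follows from (a).

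**Corollary 5.3.** *Assume that all simple factors of $G$ are of classical type, so that $\Gamma$ is an elementary abelian $2$-group. Give $\mathbf V=\Gamma\times\operatorname{Hom}(\Gamma,\pm1)$ the quadratic form $(g,\sigma)\mapsto\sigma(g)$.*

*Each $F$-stable cell $C$ of $X$ belonging to $\mathbf c$ determines a coset $U_C\subset\mathbf V$ of a maximal totally singular subspace. The part of $\bar{\mathbf Q}_l[X^F]$ belonging to $\mathbf c$ is*
$$\bigoplus_C\ \bigoplus_{v\in U_C}\rho_v .$$

Orbits in $Y$ which are not $F$-stable contribute nothing to $\vartheta$. Consider an $F$-stable orbit, a point $y$ in it, and its stabilizer $\Gamma'$. Choose $g_0$ with $g_0Fy=y$.

The orbit contributes to $\vartheta(g)$ only if $g\in\Gamma'g_0$. In that case it contributes $\operatorname{Ind}_{\Gamma'}^\Gamma\theta_g$, where $\theta_g$ is the character of $\Gamma'$ on the line $\operatorname{Hom}(y,gFy)$. This induced representation is multiplicity free.

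For $h\in\Gamma'$, the group $\Gamma'$ acts on $\operatorname{Hom}(y,hy)$ by conjugation in the twisted group algebra. It therefore acts by $\psi(h,\cdot)$, where $\psi$ is an alternating bicharacter. Composition gives an equivariant isomorphism
$$\operatorname{Hom}(y,hy)\otimes\operatorname{Hom}(y,g_0Fy)\cong\operatorname{Hom}(y,hg_0Fy),$$
so $\theta_{hg_0}=\psi(h,\cdot)\theta_{g_0}$. Hence the pairs $(g,\sigma)$ which occur form a coset of
$$U=\{(h,\sigma);\ h\in\Gamma',\ \sigma|_{\Gamma'}=\psi(h,\cdot)\}.$$
This subspace has $|\Gamma|$ elements, and on it $\sigma(h)=\psi(h,h)=1$. The corollary follows.

Note that the coset is $U$ itself exactly when it contains $(1,1)$. This happens exactly when $F$ is isomorphic to the identity module functor on the summand attached to $C$. In type $A$ the corollary says that the multiplicity is the number of $F$-stable cells of $X$ belonging to $\mathbf c$.

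**5.4.** Here is a small example in which a cuspidal representation appears. Let $q$ be odd, $G=SO_5$ and $X=SO_5/SO_4$. There are four $B$-orbits on $X$, all with connected stabilizers, and two of them are closed.

The constant sheaf has level $4$. The other three simple objects have level $1$ and form a single cell. The corresponding family has four members, and $\Gamma=\mathbf Z/2$. By Corollary 5.3 exactly two of them occur in $\bar{\mathbf Q}_l[X^F]$, each once.

Apply Corollary 5.3 to $G/B_0$, for which $F$ is the identity module functor. It shows that the three principal series members of the family are the three singular vectors of $\mathbf V$. So the cuspidal member is the remaining vector.

If $SO_4$ is non-split, $F$ exchanges the two closed orbits. Then $U_C$ is the complement of a singular line, and the cuspidal unipotent representation of $SO_5(\mathbf F_q)$ occurs exactly once.

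**5.5.** Two things are not done here. We have not tabulated the sets $Y$, their cocycles and the action of $F$ for individual spherical varieties. Also, the labels $(g,\sigma)$ in 5.1 are those supplied by Theorem 3.6 and [BFO1]; we have not compared them entry by entry with Lusztig's tables. Theorems 3.6 and 4.2 do not depend on a labelling, and they include the exceptional cells.
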